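\documentclass[lettersize,onecolumn]{IEEEtran}

\usepackage{amsmath,amssymb,amsthm}

\allowdisplaybreaks

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\cW}{\mathcal W}
\newcommand{\Core}{\operatorname{Core}}
\newcommand{\Deg}{\operatorname{Deg}}
\newcommand{\Size}{\operatorname{Size}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Limits of Sherali--Adams Refutations for Colorability of Sparse Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We ask how hard it is for the Sherali--Adams linear programming hierarchy
to prove that a sparse random graph is not $k$-colorable. For fixed
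$k\geq3$ and $d\geq k$, we consider random $d$-regular graphs and
Erd\H{o}s--R\'enyi graphs of average degree $d$. We show that, with high
probability, every refutation has degree $n^{\Omega(\log k/\log d)}$ and
size $\exp(n^{\Omega(\log k/\log d)})$, with no restriction on its
coefficients. For random regular graphs, both bounds are optimal up to an
absolute constant factor in the exponent of $n$. They hold in particular
for three colors and arbitrarily large $d$, where a single semidefinite
program gives a refutation. The proof modifies the uniform distribution on
the proper colorings of each small subgraph so that peeling off leaves and
long paths preserves all remaining marginals exactly. The same
construction applies to homomorphisms into any fixed nonbipartite graph.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

A random graph with $n$ vertices and large constant average degree $d$ has
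chromatic number about $d/(2\log d)$~\cite{Luczak,FriezeLuczak}. The lower
bound comes from a first-moment argument, which supplies no certificate
for any particular graph. Semidefinite programming does supply one when
the number of colors is small: the Lov\'asz theta function refutes
$k$-colorability of a random $d$-regular graph once
$d\geq4k^2$~\cite{BKM}.

The standard approach through linear programming is the Sherali--Adams
hierarchy~\cite{SA}. Its level $t$ asks for a probability distribution on
the proper colorings of every set of at most $t$ vertices, such that these
distributions agree on intersections. This is a linear program of size
$n^{O(t)}$. When it is infeasible, duality produces a polynomial identity
of degree at most $t$ that refutes colorability.

For other basic proof systems, the complexity of such refutations is
understood. Beame, Culberson, Mitchell, and Moore~\cite{BCMM} proved
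exponential lower bounds for resolution on sparse random graphs. Conneryd,
de Rezende, Nordstr\"om, Pang, and Risse~\cite{CdRNPR} pointed out that,
almost two decades later, no superconstant degree lower bound was known on
these graphs for any algebraic or semialgebraic system. They settled the
algebraic case by proving linear lower bounds for Nullstellensatz and
polynomial calculus. For Sherali--Adams, linear lower bounds are known on
graphs produced by reductions~\cite{AO}, but to our knowledge the question
for sparse random graphs has remained open. When $d\geq4k^2$, it cannot be
answered through a sum-of-squares lower bound, because that system has
refutations of degree two.

In this paper, we answer the question for every $k\geq3$. We give an
explicit constant $c_*=c_*(k,d)>0$ such that, with high probability, every
Sherali--Adams refutation has degree at least $n^{c_*-o(1)}$. For
$k\leq d$, the constant has order $\log k/\log d$. The degree bound extends
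to Erd\H{o}s--R\'enyi graphs whose average degree is as large as a small
power of $n$.

We also prove that, for fixed $d$, every refutation contains at least
$\exp(n^{c_*-o(1)})$ monomials, whatever its degree and coefficients. On
random regular graphs, an adaptation of an argument of O'Donnell and
Schramm~\cite{OS} gives upper bounds of the same form. The optimal degree
and the logarithm of the optimal size are therefore both
$n^{\Theta(\log k/\log d)}$. We do not determine the constant factor in
this exponent.

Our starting point is Zhu's analysis of redundant parity checks for peeling
decoding of random LDPC codes~\cite{Zhu}. There, checks generated by trees
have no effect on a stopping set, so every useful check reduces to a cyclic
skeleton. The skeletons are counted by cyclomatic number, and the resulting
stopping set is shown to survive small deletions. We follow the same plan,
with marginals of distributions in the role of parity checks. One step has
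to be replaced. In~\cite{Zhu}, the relevant skeletons meet few coordinates,
and these can be discarded. Here, cycles of logarithmic length run
throughout the graph, and each of them changes the marginals by a small
nonzero amount. Our main construction cancels these changes exactly,
without giving any weight to an improper coloring.

The closest earlier lower bounds concern optimization problems. Following
work that decomposes locally sparse graphs along long
paths~\cite{ABLT,dlVKM}, Charikar, Makarychev, and Makarychev~\cite{CMM}
obtained integrality gaps at level $n^{\Omega(1)}$ for maximum cut, vertex
cover, and unique games. Ghosh and Tulsiani~\cite{GT} treated all maximum
constraint satisfaction problems at level $\Omega(\log n/\log\log n)$.
These constructions use noise to suppress long-range correlations. The
noise violates a small fraction of the constraints, and the violations are
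charged to the objective. A lower bound for refuting colorability must
instead give every violation probability zero.

Other work on hard constraints concerns different hierarchies or different
instances. Chan, Ng, and Peng~\cite{CNP} treat convex hierarchies on random
instances under a pairwise-independence type of condition, which graph
coloring does not satisfy. Coloring of random graphs is known to be hard
for local consistency and cohomological consistency~\cite{CN,CGP}, neither
of which requires consistent probabilities. Ciardo and
\v{Z}ivn\'y~\cite{CZ} use specially constructed graphs to show that no
constant Sherali--Adams level solves approximate coloring. Among our tools,
the use of a maximal closure goes back to~\cite{AR}, see also~\cite{KMOW}.
The expansion of edge weights in which trees contribute nothing is the one
behind the loop series~\cite{CC}, and size bounds by random restriction are
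standard~\cite{BP}. The cancellation uses the finitely dependent colorings
of Holroyd and Liggett~\cite{HL} and of Holroyd, Hutchcroft, and
Levy~\cite{HHL}.

Section~\ref{sec:model} defines the proof system and the local
distributions. The results are stated in Section~\ref{sec:results} and
proved in Section~\ref{sec:proofs}. Section~\ref{sec:discussion} discusses
what remains open. The appendix contains the counting estimates, two
one-dimensional constructions, and the upper bound.

\section{Local distributions under hard constraints}
\label{sec:model}

Graphs are finite and simple unless stated otherwise, and logarithms are
natural. A \emph{trail} is a walk with no repeated edge, and its length is
its number of edges. Fix $k\geq3$ and put $\beta:=k-1$.

For a graph $G=(V,E)$, introduce variables $x_{v,a}$ and $\bar x_{v,a}$ for
$v\in V$ and $a\in[k]$. They stand for the statement that $v$ has color $a$
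and for its negation. The \emph{axioms} are the polynomials
\[
    x_{v,a}^2-x_{v,a},\qquad
    x_{v,a}+\bar x_{v,a}-1,\qquad
    \sum_{a\in[k]}x_{v,a}-1,\qquad
    x_{v,a}x_{v,a'}\ \ (a\neq a'),\qquad
    x_{u,a}x_{v,a}\ \ (uv\in E).
\]
A \emph{Sherali--Adams refutation} is an identity of real polynomials
\begin{equation}
    p_0+\sum_{g\text{ axiom}}p_g\,g=-1
    \label{eq:refutation}
\end{equation}
in which $p_0$ has nonnegative coefficients. Its \emph{degree} is the
largest degree of $p_0$ or of a product $p_gg$. Its \emph{monomials} are
those of $p_0$ and of the multipliers $p_g$, and its \emph{size} is their
total number. We write $\Deg_k(G)$ and $\Size_k(G)$ for the minimum degree
and the minimum size. Both are infinite when $G$ is $k$-colorable.

A \emph{level-$t$ family of colorings} assigns to every $S\subseteq V$ with
$|S|\leq t$ a probability distribution $D_S$ on the proper $k$-colorings of
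$G[S]$, such that $D_S$ is the marginal of $D_{S'}$ whenever
$S\subseteq S'$. A monomial \emph{mentions} $v$ if it contains some
$x_{v,a}$ or $\bar x_{v,a}$. A partial coloring \emph{kills} a monomial if
it sets one of its variables to zero. We use the usual duality between
families and refutations in the following form.

\begin{proposition}
\label{prop:duality}
Let $G$ have $n$ vertices, and let $t\geq2$.
\begin{enumerate}
\item[(i)] Let $W\subseteq V$ and $c:W\to[k]$. Suppose that $G$ has a
level-$t$ family of colorings in which each $v\in W$ always receives the
color $c(v)$. Then every refutation has a monomial that mentions more than
$t-2$ vertices and is not killed by $c$.
\item[(ii)] If $G$ has no level-$t$ family of colorings, then
$\Deg_k(G)\leq t$ and $\Size_k(G)\leq(kn+1)^{t+1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), define a linear functional by sending each monomial that mentions
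at most $t$ vertices to its expectation under the family, and every other
monomial to zero. It is nonnegative on monomials, sends $1$ to $1$, and
vanishes on killed monomials. Let $\mu$ be a monomial and $g$ an axiom. If
$\mu$ is killed, then so is every monomial of $\mu g$. If $\mu$ mentions at
most $t-2$ vertices, then $\mu g$ involves a set $S$ of at most $t$ vertices
and vanishes on the support of $D_S$. In both cases $\mu g$ is sent to zero.
If every monomial of a refutation were of one of these two kinds, the left
side of \eqref{eq:refutation} would be sent to a nonnegative number, which
is impossible.

For (ii), take an unknown $z_\alpha$ for each partial coloring $\alpha$ of
at most $t$ vertices. Impose $z_\alpha\geq0$ for proper $\alpha$ and
$z_\alpha=0$ for improper $\alpha$. Also impose
$\sum_az_{\alpha\cup\{v\mapsto a\}}=z_\alpha$ whenever $\alpha$ colors fewer
than $t$ vertices and does not color $v$. By hypothesis, these constraints
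imply $z_\varnothing\leq0$. Farkas' lemma gives an identity of linear forms
\[
    \sum_\alpha r_\alpha z_\alpha
    +\sum_{\alpha,v}r_{\alpha,v}
        \Bigl(\sum_az_{\alpha\cup\{v\mapsto a\}}-z_\alpha\Bigr)
    =-z_\varnothing
\]
with $r_\alpha\geq0$ for proper $\alpha$. Substitute
$\prod_vx_{v,\alpha(v)}$ for $z_\alpha$. The monomial of an improper
$\alpha$ is a multiple of an edge axiom, so the result is a refutation. Its
degree is at most $t$, and its size is at most $(n+1)(kn+1)^t$.
\end{proof}

The size bound requires distributions in which some vertices have shorter
lists of colors, so we work in a more general setting. A \emph{Markov
system} on $G$ consists of a finite probability space $(\Omega_v,\pi_v)$ for
each vertex and a kernel $\psi_{uv}:\Omega_u\times\Omega_v\to[0,\infty)$ for
each ordered pair of adjacent vertices, such that
\[
    \psi_{uv}(a,a')=\psi_{vu}(a',a),
    \qquad
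    \sum_{a\in\Omega_u}\pi_u(a)\psi_{uv}(a,a')=1.
\]
A labeling $y=(y_v)$ of a subgraph, with $y_v\in\Omega_v$, is
\emph{admissible} if $\psi_{uv}(y_u,y_v)>0$ on all its edges. Level-$t$
families of admissible labelings are defined as for colorings.

Put $f_{uv}:=\psi_{uv}-1$. Let $T_{uv}:L^2(\pi_v)\to L^2(\pi_u)$ be the
operator
\[
    (T_{uv}\varphi)(a):=\sum_{a'}\pi_v(a')f_{uv}(a,a')\varphi(a'),
\]
and let $\lambda_{uv}=\lambda_{vu}$ be its norm. Kernels are composed by
integrating over the label of the common vertex. For a trail $P$, let
$\psi_P$ and $f_P$ be the compositions of the kernels $\psi$ and $f$ along
$P$. Composing $f_{uv}$ with a constant kernel on either side gives zero.
Hence
\begin{equation}
    \psi_P=1+f_P.
    \label{eq:path-kernel}
\end{equation}

For $\kappa,\lambda\in(0,1)$, we call the system
\emph{$(\kappa,\lambda)$-mixing} if
\begin{enumerate}
\item[(M1)] $\pi_v(a)\geq\kappa$ for all $v$ and $a\in\Omega_v$, and
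$\lambda_e\leq1-\kappa$ for every edge $e$;
\item[(M2)] $\prod_{e\in P}\lambda_e\leq\lambda^m/\kappa$ for every trail
$P$ of length $m$;
\item[(M3)] every cycle of $G$ has an admissible labeling.
\end{enumerate}
The value $f_P(a,a')$ is a matrix element of a product of the operators
$T_{uv}$ between two functions of norm at most $\kappa^{-1/2}$. Thus, for a
trail of length $m$,
\begin{equation}
    \|f_P\|_\infty\leq\kappa^{-2}\lambda^m.
    \label{eq:decay}
\end{equation}

The \emph{coloring system} has $\pi_v$ uniform on $[k]$ and
$\psi_{uv}(a,a')=(k/\beta)\1\{a\neq a'\}$. Its admissible labelings are the
proper colorings. Each $T_{uv}$ multiplies mean-zero functions by
$-1/\beta$, so this system is $(1/k,1/\beta)$-mixing on every graph.

\section{Main results}
\label{sec:results}

We consider two random graphs $G_n$ on $n$ vertices. In the \emph{regular
model}, $d\geq3$ is a fixed integer, $dn$ is even, and $G_n$ is a uniformly
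random $d$-regular graph. In the \emph{binomial model}, each edge is present
independently with probability $d/n$. Set
\[
    c_*:=\frac{\log\beta}{6\log d+\log\beta},
    \qquad
    c^*:=\frac{\log\beta}{\log d-\log(4\beta^2)},
\]
where $c^*$ is used only for $d>4\beta^2$.

The first result is the degree lower bound.

\begin{theorem}
\label{thm:degree}
Fix $k\geq3$ and $\gamma\in(0,1)$. There is $\delta=\delta(k,\gamma)>0$ for
which the following holds in the regular model, and in the binomial model
with $3\leq d=d(n)\leq n^\delta$. With probability $1-o(1)$, the graph
$G_n$ has a family of $k$-colorings of level at least
$n^{(1-\gamma)c_*}+2$. In particular,
\[
    \Deg_k(G_n)\geq n^{(1-\gamma)c_*}.
\]
\end{theorem}

For fixed $d$, the level is polynomial in $n$. At the other end of the
range, let $d=n^\theta$ with $\theta>0$ small and fixed. With high
probability the chromatic number is then $n^{\theta-o(1)}$, and yet the case
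$\gamma=1/8$ of the theorem gives $\Deg_3(G_n)\geq2^{1/(7\theta)}$.

A degree bound does not exclude short refutations that use a few monomials
of large degree. The next theorem excludes them, with the same exponent.

\begin{theorem}
\label{thm:size}
Fix $k\geq3$, $d\geq3$, and $\gamma\in(0,1)$. In both models, with
probability $1-o(1)$,
\[
    \Size_k(G_n)\geq\exp\bigl(n^{(1-\gamma)c_*}\bigr).
\]
\end{theorem}

The following upper bound is a version for coloring of the argument
in~\cite{OS}. Appendix~\ref{app:upper} contains a proof.

\begin{proposition}
\label{prop:upper}
Fix $k\geq3$ and $d>4\beta^2$. In the regular model, with probability
$1-o(1)$,
\[
    \Deg_k(G_n)\leq n^{c^*},
    \qquad
    \Size_k(G_n)\leq\exp\bigl(n^{c^*}\bigr).
\]
\end{proposition}

Together, these bounds determine the order of the exponent uniformly in $k$
and $d$.

\begin{corollary}
\label{cor:tight}
Fix $3\leq k\leq d$ and put $\vartheta:=\log(k-1)/\log d$. In the regular
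model, with probability $1-o(1)$, either $G_n$ is $k$-colorable or both
$\Deg_k(G_n)$ and $\log\Size_k(G_n)$ lie between $n^{\vartheta/7}$ and
$n^{5\vartheta}$.
\end{corollary}

\begin{proof}
Since $\beta<d$, we have $c_*>\vartheta/7$, and the lower bounds follow from
Theorems~\ref{thm:degree} and~\ref{thm:size}. If $d\geq\beta^5$, then
$4\beta^2\leq\beta^4\leq d^{4/5}$. Hence $c^*\leq5\vartheta$, and
Proposition~\ref{prop:upper} applies. If $d<\beta^5$, then $5\vartheta>1$,
and it suffices to apply Proposition~\ref{prop:duality}(ii) with $t=n$.
\end{proof}

The construction also tolerates constraints much stricter than
three-colorability. Let $C_{2r+1}$ denote the cycle of length $2r+1$.

\begin{theorem}
\label{thm:homomorphism}
Fix $r\geq1$ and $d\geq3$. There is $c=c(r,d)>0$ such that, in both models
and with probability $1-o(1)$, either $G_n$ contains an odd cycle shorter
than $2r+1$, or it has a family of homomorphisms to $C_{2r+1}$ of level at
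least $n^c$.
\end{theorem}

The conclusion passes to every target graph whose shortest odd cycle has
length $2r+1$. Thus, for a nonbipartite target, an odd cycle that is too
short is the only obstruction that the first $n^c$ levels detect in $G_n$.

\section{Proofs of the main results}
\label{sec:proofs}

The three theorems come from one deterministic statement,
Theorem~\ref{thm:extension}, which turns a mixing Markov system on a locally
sparse graph into a family of high level.
Section~\ref{sec:peeling} defines a peeling process and shows that it
reduces small subgraphs to a canonical core.
Section~\ref{sec:weights} constructs weights whose marginals are unchanged
by peeling. Section~\ref{sec:stability} shows that mixing survives the
precoloring of a scattered set of vertices, and Section~\ref{sec:main}
applies these results to random graphs.

\subsection{Peeling and cyclic reduction of small subgraphs}
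\label{sec:peeling}

The \emph{excess} of a connected graph $C$ is
$\ex(C):=|E(C)|-|V(C)|$, which is one less than its cyclomatic number. For
integers $N\geq1$ and $L\geq2$, we call $G$ \emph{$(N,L)$-sparse} if every
connected subgraph $C$ with at most $N$ edges satisfies
\[
    \ex(C)\leq\frac{|E(C)|}{3L}.
\]
This condition allows short cycles and vertices of large degree.

Given $S\subseteq V(C)$, call a vertex a \emph{branch vertex} if it lies in
$S$ or has degree at least three. A \emph{chain} is a trail of positive
length, taken up to reversal, whose ends are branch vertices and whose
interior vertices are not.

\begin{lemma}
\label{lem:chains}
Let $C$ be connected, and let every vertex outside $S\subseteq V(C)$ have
degree at least two. Suppose that $S\neq\varnothing$ or $\ex(C)\geq1$. Then
the chains partition $E(C)$. There are at most $3|S|+2\ex(C)$ branch
vertices and at most $3|S|+3\ex(C)$ chains.
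\end{lemma}

\begin{proof}
There is at least one branch vertex, and all other vertices have degree two.
Hence the chains partition the edges. Replacing each chain by an edge gives
a multigraph with $v'$ vertices and $e'=v'+\ex(C)$ edges. Counting degrees
gives $2e'\geq3(v'-|S|)$, and both bounds follow.
\end{proof}

The next two counting estimates are proved in Appendix~\ref{app:counting}.

\begin{lemma}
\label{lem:random-sparse}
Let $N=N(n)$ and $L=L(n)$ satisfy $NL^3d^{3L}=o(n)$. In the regular model,
and in the binomial model with $d=d(n)\geq3$, the graph $G_n$ is
$(N,L)$-sparse with probability $1-o(1)$.
\end{lemma}

\begin{lemma}
\label{lem:trails}
There is an absolute constant $A\geq1$ with the following property. If $G$
is $(N,L)$-sparse and $N\geq14L$, then for any vertices $u$ and $v$,
possibly equal, there are at most $A$ trails from $u$ to $v$ of length
between $1$ and $2L$.
\end{lemma}

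A \emph{thread} of a subgraph $H$ is a trail $u_0u_1\cdots u_L$ in $H$ whose
interior vertices $u_1,\ldots,u_{L-1}$ have degree two in $H$. Each interior
vertex occurs only once on the thread, although $u_0=u_L$ is possible. A
\emph{peeling move} deletes either one vertex of degree at most one or all
interior vertices of one thread. The move \emph{avoids} $S$ if it deletes no
vertex of $S$. In analogy with stopping sets, we call $H$ an
\emph{$S$-stopping subgraph} if $S\subseteq V(H)$, every component of $H$
meets $S$, and no move in $H$ avoids $S$.

\begin{proposition}
\label{prop:core}
Let $G$ be $(N,L)$-sparse, and let $|S|\leq N/(6L^2)$. Among the
$S$-stopping subgraphs with at most $N$ edges there is one, denoted by
$\Core(S)$, that contains all the others. Moreover:
\begin{enumerate}
\item[(i)] $G[S]\subseteq\Core(S)$, and $\Core(\varnothing)$ is the empty
graph;
\item[(ii)] $\Core(S)\subseteq\Core(S')$ if $S\subseteq S'$ and
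$|S'|\leq N/(6L^2)$;
\item[(iii)] every subgraph $H\supseteq\Core(S)$ with at most $N$ edges can
be reduced by peeling moves to a vertex-disjoint union of $\Core(S)$ and
zero or more cycles.
\end{enumerate}
\end{proposition}

\begin{proof}
We first show that a move in $H$ that avoids $S$ deletes no vertex of an
$S$-stopping subgraph $H'\subseteq H$. A vertex of $H'$ outside $S$ has
degree at least two in $H'$, so only the deletion of a thread needs to be
considered. If one interior vertex of the thread lies in $H'$, then both of
its edges lie in $H'$. Continuing along the thread shows that it is a thread
of $H'$, which is impossible. It follows that the union of an $S$-stopping
subgraph and an $S'$-stopping subgraph is $(S\cup S')$-stopping.

Now let $H$ contain $S$, have at most $N$ edges, and admit no move that
avoids $S$. Let $C$ be a component of $H$ with $m$ edges, and put
$S_C:=S\cap V(C)$. If $S_C=\varnothing$ and $\ex(C)\leq0$, then $C$ is a
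cycle, because its minimum degree is at least two. Otherwise
Lemma~\ref{lem:chains} applies. Every chain has at most $L-1$ edges, since
the first $L$ edges of a longer chain would give a move that avoids $S$.
Therefore
\[
    m\leq3(L-1)\bigl(|S_C|+\ex(C)\bigr)
    \leq3L|S_C|+\Bigl(1-\frac1L\Bigr)m,
\]
and so $m\leq3L^2|S_C|$. Thus all components disjoint from $S$ are cycles,
and the other components have at most $3L^2|S|\leq N/2$ edges in total.

In particular, an $S$-stopping subgraph with at most $N$ edges has at most
$N/2$ edges. The collection of these subgraphs is therefore closed under
unions. It contains the edgeless graph on $S$, as well as that graph with
any one edge of $G[S]$ added. This proves the existence of $\Core(S)$ and
part (i). For (ii), the graph $\Core(S)\cup\Core(S')$ is $S'$-stopping and
has at most $N$ edges.

For (iii), perform moves that avoid $S$ for as long as possible. By the
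first paragraph, the final graph contains $\Core(S)$. Its components that
meet $S$ form an $S$-stopping subgraph, which equals $\Core(S)$ by
maximality. Its other components are cycles.
\end{proof}

\subsection{Weights that are invariant under peeling}
\label{sec:weights}

Consider weights on the labelings of a subgraph $H$ of the form
\begin{equation}
    w_H(y):=F_H(y)\prod_{v\in V(H)}\pi_v(y_v)
        \prod_{uv\in E(H)}\psi_{uv}(y_u,y_v).
    \label{eq:weight}
\end{equation}
With $F_H=1$, summing over the label of a leaf gives the weight of the
smaller graph, so attached trees have no effect. By
\eqref{eq:path-kernel}, however, summing over the interior of a thread $P$
leaves an unwanted factor $1+f_P$. The next theorem provides correction
factors that remove this error for all threads at once.

\begin{theorem}
\label{thm:weights}
Fix $\kappa\in(0,1)$ and $0<\lambda<\rho<1$. There is
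$L_0=L_0(\kappa,\lambda,\rho)$ such that the following holds for $L\geq L_0$
and $N=\lfloor\rho^{-L/2}\rfloor$. Let $G$ be an $(N,L)$-sparse graph with a
$(\kappa,\lambda)$-mixing Markov system. Then there are functions $F_H$, one
for each subgraph $H$ with at most $N$ edges, such that:
\begin{enumerate}
\item[(i)] $w_H$ is the product of the weights of the components of $H$;
\item[(ii)] if a peeling move takes $H$ to $H'$, then summing $w_H$ over the
labels of the deleted vertices gives $w_{H'}$;
\item[(iii)] $|F_H(y)-1|\leq1/2$ for every labeling $y$.
\end{enumerate}
\end{theorem}

The proof uses two one-dimensional constructions, both given in
Appendix~\ref{app:blocks}. The first is a small function on a trail that
reproduces $f_P$ and vanishes when either end is summed out. Its arguments
are indexed by the positions on the trail, which may repeat a vertex.

\begin{lemma}
\label{lem:block}
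Fix $\kappa\in(0,1)$ and $0<\lambda<\rho_1<1$. There is $b\geq3$ such that,
in every $(\kappa,\lambda)$-mixing system, each trail $P=v_0\cdots v_m$ with
$m\geq b$ has a function $q_P(a_0,\ldots,a_m)$ with
$\|q_P\|_\infty\leq\rho_1^m$ and
\begin{align}
    \sum_{a_0}\pi_{v_0}(a_0)\psi_{v_0v_1}(a_0,a_1)\,q_P(a_0,\ldots,a_m)&=0,
    \label{eq:block-end}\\
    \sum_{a_1,\ldots,a_{m-1}}q_P(a_0,\ldots,a_m)
        \prod_{i=1}^{m-1}\pi_{v_i}(a_i)
        \prod_{i=1}^{m}\psi_{v_{i-1}v_i}(a_{i-1},a_i)&=f_P(a_0,a_m).
    \label{eq:block-transfer}
\end{align}
Reversing $P$ reverses the arguments of $q_P$. In particular,
\eqref{eq:block-end} holds at both ends.
\end{lemma}

The second construction cuts paths and cycles into pieces of bounded length,
so that the cuts in distant regions are exactly independent.

\begin{lemma}
\label{lem:marks}
For every $b$ there are integers $B$ and $s$, a random set $M\subseteq\Z$,
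and random sets $M^{(m)}\subseteq\Z/m\Z$ for all $m\geq s$, whose laws are
invariant under translations and reflections, such that:
\begin{enumerate}
\item[(i)] each set meets every interval of $B$ positions, and its
consecutive points are at least $b$ apart;
\item[(ii)] if $I_1,\ldots,I_j$ are disjoint finite intervals of $\Z$ or
$\Z/m\Z$, each followed by at least $s$ positions that lie in none of them,
then the restrictions of the random set to these intervals are independent.
Each is distributed as the restriction of $M$ to an interval of the same
length.
\end{enumerate}
\end{lemma}

By \eqref{eq:block-transfer}, a factor $1-q_P$ would remove the error for a
single thread $P$. Threads overlap, however, and new ones appear as the
graph is peeled. We therefore use inclusion--exclusion over all trails of a
fixed length. The random cuts make it possible to compare terms in which
these trails are joined in different ways.

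\begin{proof}[Proof of Theorem~\ref{thm:weights}]
Fix $\rho_1\in(\lambda,\rho)$. Take $b$ from Lemma~\ref{lem:block} and $B,s$
from Lemma~\ref{lem:marks}, and set
\[
    K_1:=B+b,\qquad K:=K_1+b,\qquad \ell:=L-2K.
\]
We take $L$ large enough that $\ell\geq s+K$ and $N\geq14L$.

\emph{Definition of $F_H$.}
A \emph{transition} at a vertex is an unordered pair of distinct edges
incident to it. A \emph{window} is a trail of length $\ell$ in $H$, taken up
to reversal. Its consecutive edges form $\ell-1$ transitions. A set $\cW$ of
windows is \emph{compatible} if, among the transitions of its windows, any
two distinct transitions at the same vertex are disjoint. Each edge then
lies in at most one of these transitions at each of its ends. The
transitions therefore link the edges covered by $\cW$ into edge-disjoint
trails, which we call \emph{strands}. A strand with $m$ edges is \emph{open}
if it has $m-1$ transitions and \emph{closed} if it has $m$. Every window
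runs along one strand, so $m\geq\ell$.

We mark transitions at random, independently on different strands. On an
open strand, number the transitions $1,\ldots,m-1$ and mark those in
$M\cap[b,m-b]$. On a closed strand, mark those in $M^{(m)}$. By invariance,
the law of the marks does not depend on the numbering chosen. Cutting the
strands at the marked transitions gives trails that we call \emph{blocks}.
Each block has length between $b$ and $K_1$. Define
\begin{equation}
    F_H(y):=\sum_{\cW\text{ compatible}}(-1)^{|\cW|}\,
        \E\prod_{P\text{ block}}q_P(y_P),
    \label{eq:correction}
\end{equation}
where the expectation is over the marks and $y_P$ is the sequence of labels
along $P$. The empty set contributes $1$. Windows and marks are chosen
separately in each component of $H$, which proves (i).

\emph{Deletion of a vertex of degree at most one.}
The case of an isolated vertex is immediate. Suppose that $v$ has a single
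incident edge $e$. If $\cW$ covers $e$, then $v$ is an end of a block. The
label $y_v$ appears only in $\pi_v$, in $\psi_e$, and as an end argument of
that block. The term vanishes by \eqref{eq:block-end} when we sum over
$y_v$. The sets $\cW$ that do not cover $e$ are the compatible sets of
$H-v$, and for them the sum over $y_v$ equals one.

\emph{Deletion of a thread.}
Let $u_0\cdots u_L$ be a thread, and let $\tau_h$ be the only transition at
$u_h$, for $1\leq h\leq L-1$. Consider the central window
\[
    \omega:=u_Ku_{K+1}\cdots u_{L-K}.
\]
Its transitions are at vertices of degree two, so adding or removing
$\omega$ preserves compatibility. We pair each compatible set $\cW$ not
containing $\omega$ with $\cW':=\cW\cup\{\omega\}$. The two sets have
opposite signs in \eqref{eq:correction}. Their transitions can differ only
among $\tau_{K+1},\ldots,\tau_{L-K-1}$.

Call $\tau_h$ \emph{inner} if $K_1<h<L-K_1$, and call all other transitions
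of $H$ \emph{outer}. We claim that the set of marked outer transitions has
the same law for $\cW$ and $\cW'$. The outer transitions that occur split
into maximal runs of consecutive transitions, and these runs are the same
for both sets. A run that is an entire closed strand is treated identically
in both cases. A strand that leaves a run and later reaches an outer
transition must pass through all $L-2K_1-1\geq s$ inner transitions. By
Lemma~\ref{lem:marks}(ii), the restrictions of the random sets to the
remaining runs are independent in both cases, with laws that depend only on
the lengths of the runs. Finally, a point of the random set is marked
exactly when its strand continues for at least $b-1$ transitions in each
direction. Since $K=K_1+b$, this condition at an outer transition does not
involve $\tau_{K+1},\ldots,\tau_{L-K-1}$. This proves the claim.

Couple the two markings so that they agree on outer transitions, and fix an
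outcome. Call $h\in\{1,\ldots,L-1\}$ a \emph{break} if $\tau_h$ is absent or
marked. Blocks have at most $K_1$ edges, so the first break $i$ and the last
break $j$ satisfy $i\leq K_1$ and $j\geq L-K_1$. In particular, $i$ and $j$
are the same for $\cW$ and $\cW'$. Put $Q:=u_i\cdots u_j$. Every block is
contained in $Q$ or is edge-disjoint from it. The blocks of the second kind
are determined by the unmarked outer transitions, so they also agree for
$\cW$ and $\cW'$.

Now sum over the labels of $u_{i+1},\ldots,u_{j-1}$. By
\eqref{eq:block-transfer}, the factors belonging to $Q$ give a composition
of kernels, with $f_P$ for each block $P$ in $Q$ and $\psi_e$ for each
uncovered edge $e$. This composition equals
\[
    \begin{cases}
        f_Q,&\text{if $Q$ contains a block},\\
        1+f_Q,&\text{otherwise}.
    \end{cases}
\]
For $\cW'$, the first case always holds. Thus the paired terms cancel if
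$\cW$ covers an edge of $Q$. Otherwise their sum is the term of $\cW$ with
the edges and interior vertices of $Q$ removed.

In the latter case, continue by summing over the labels of
$u_i,u_{i-1},\ldots,u_1$ and of $u_j,u_{j+1},\ldots,u_{L-1}$, in these
orders. Each vertex has only one remaining edge when its turn comes. The sum
equals one if that edge is uncovered. At the first covered edge, it equals
zero by \eqref{eq:block-end}. Hence only the sets $\cW$ that cover no edge
of the thread contribute. These are the compatible sets of $H'$, and each
contributes its term in $w_{H'}$. This completes the proof of (ii).

\emph{Size of the correction.}
Grouping the terms of \eqref{eq:correction} by their strands gives
\[
    F_H(y)=\sum_{\mathcal S}\prod_{\Gamma\in\mathcal S}
        \alpha(\Gamma)\Phi_\Gamma(y).
\]
Here $\mathcal S$ ranges over sets of pairwise edge-disjoint strands, and
$\Phi_\Gamma$ is the expected product of the block functions on $\Gamma$.
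The coefficient $\alpha(\Gamma)$ is the sum of $(-1)^{|\cW|}$ over the sets
of windows along $\Gamma$ that together contain all its transitions. If
$\Gamma$ has $m$ edges, then $|\Phi_\Gamma|\leq\rho_1^m$.

On an open strand, the starting positions of the windows must include $0$
and $m-\ell$, and consecutive starting positions must differ by at most
$\ell-1$. Summing over these differences shows that $-\alpha(\Gamma)$ is the
coefficient of $z^{m-\ell}$ in
\[
    \frac1{1+z+\cdots+z^{\ell-1}}=\frac{1-z}{1-z^\ell}.
\]
Thus $|\alpha(\Gamma)|\leq1$. On a closed strand, the same gap condition
holds cyclically. There are at most $\ell^2$ choices for the smallest and
largest starting positions in $\{0,\ldots,m-1\}$. For each choice, the
remaining sum is, up to sign, a coefficient of the same series. Hence
$|\alpha(\Gamma)|\leq L^2$ in all cases.

The graph $H$ has at most $2N$ nonisolated vertices. Splitting a trail into
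pieces of length at most $2L$ and applying Lemma~\ref{lem:trails} shows that
there are at most $2N(2AN)^{\lceil m/(2L)\rceil}$ possible strands with $m$
edges. For $m\geq\ell$,
\[
    \frac L2\Bigl(1+\Bigl\lceil\frac m{2L}\Bigr\rceil\Bigr)
    \leq\max\{L,m\}\leq m+2K.
\]
Since $N\leq\rho^{-L/2}$, we obtain
\[
    \sum_\Gamma|\alpha(\Gamma)|\,\|\Phi_\Gamma\|_\infty
    \leq
    \varepsilon_L:=4AL^2\rho^{-2K}
    \sum_{m\geq\ell}\Bigl((2A)^{1/(2L)}\frac{\rho_1}{\rho}\Bigr)^m.
\]
As $\rho_1<\rho$ and $K$ is fixed, $\varepsilon_L\to0$ when $L\to\infty$.
Dropping the requirement that the strands be edge-disjoint gives
$|F_H-1|\leq e^{\varepsilon_L}-1$, which proves (iii).
\end{proof}

Placing these weights on the cores gives the local distributions.

\begin{theorem}
\label{thm:extension}
Under the hypotheses of Theorem~\ref{thm:weights}, the graph $G$ has a
family of admissible labelings of level $\lfloor N/(6L^2)\rfloor$.
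\end{theorem}

\begin{proof}
Let $H$ have at most $N$ edges. By \eqref{eq:weight} and
Theorem~\ref{thm:weights}(iii), the weight $w_H$ is positive on admissible
labelings and zero on all others. Let $Z(H)$ be its total mass.
Proposition~\ref{prop:core}(iii) with $S=\varnothing$, together with
Theorem~\ref{thm:weights}(i)--(ii), expresses $Z(H)$ as a product of masses
of cycles. These are positive by (M3), so $Z(H)>0$.

For $|S|\leq N/(6L^2)$, let $D_S$ be the marginal on $S$ of the probability
distribution $w_{\Core(S)}/Z(\Core(S))$. Since $G[S]\subseteq\Core(S)$, it
is supported on admissible labelings of $G[S]$. If $S\subseteq S'$, then
peeling reduces $\Core(S')$ to a vertex-disjoint union of $\Core(S)$ and
cycles. The marginal of $w_{\Core(S')}$ on the vertices of $\Core(S)$ is
therefore a constant multiple of $w_{\Core(S)}$. After normalization, this
shows that $D_S$ is the marginal of $D_{S'}$.
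\end{proof}

\subsection{Stability under precoloring}
\label{sec:stability}

To eliminate monomials of large degree, we will fix the colors of many more
vertices than the level of the family. This cannot be done by conditioning.
Instead, we delete those vertices and adjust the Markov system next to them.

Fix an integer $R\geq4$. Call a vertex \emph{good} if its distance from
every cycle of length at most $R$ is at least two. A set $W$ is
\emph{scattered} if it consists of good vertices at pairwise distance
greater than $R$.

\begin{lemma}
\label{lem:precoloring}
Let $W$ be scattered in $G$, and let $c:W\to[k]$. Then $G-W$ carries a
$(k^{-2},\lambda_R)$-mixing Markov system, where
$\lambda_R:=\beta^{-1+2/(R-1)}$. Its admissible labelings are the proper
colorings in which no neighbor of a vertex $v\in W$ has color $c(v)$.
\end{lemma}

\begin{proof}
Let $U$ be the set of neighbors of $W$. Each $u\in U$ has a unique neighbor
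in $W$, whose color we denote by $c_u$. No trail in $G-W$ of length between
$1$ and $R-2$ has both ends in $U$. Indeed, if the ends had different
neighbors in $W$, these neighbors would be at distance at most $R$. If they
had the same neighbor $v$, there would be a cycle of length at most $R$
through $v$ or through a neighbor of $v$. In particular, $U$ is independent.

Let $\pi_u$ be uniform on $[k]\setminus\{c_u\}$ for $u\in U$, and uniform on
$[k]$ otherwise. On edges disjoint from $U$, use the coloring system. For an
edge $uv$ of $G-W$ with $u\in U$, set
\[
    \psi_{uv}(a,a'):=
    \begin{cases}
        1,&a'=c_u,\\
        0,&a'=a,\\
        (k-1)/(k-2),&\text{otherwise}.
    \end{cases}
\]
This kernel has average one in each argument, and the admissible labelings
are as stated. For a mean-zero function $\varphi$ on $\Omega_u$, the
function $T_{vu}\varphi$ vanishes at $c_u$ and equals $-\varphi/(k-2)$
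elsewhere. Thus
\[
    \lambda_{uv}^2=\frac{k-1}{k(k-2)^2}\leq\frac23,
\]
and (M1) holds with $\kappa=k^{-2}$.

A trail of length $m$ visits $U$ at most $1+m/(R-1)$ times, so at most
$2+2m/(R-1)$ of its edges meet $U$. Every other edge has
$\lambda_e=1/\beta$. The product of the norms along the trail is therefore
at most $\beta^2\lambda_R^m$, which gives (M2). Finally, every cycle has a
vertex outside $U$. Since all lists have at least two colors, we can color
greedily around the cycle and finish at that vertex, which has at least
three. This gives (M3).
\end{proof}

\subsection{Random graphs and the main proofs}
\label{sec:main}

We use the same parameters for Theorems~\ref{thm:degree}
and~\ref{thm:size}. Put $\eta:=\gamma/4$ and $\rho:=\beta^{-(1-\eta)}$, and
set
\[
    L^*:=\frac{2\log n}{6\log d+\log\beta},\qquad
    L:=\lfloor(1-\eta)L^*\rfloor,\qquad
    N:=\lfloor\rho^{-L/2}\rfloor,\qquad
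    t:=\Bigl\lfloor\frac N{6L^2}\Bigr\rfloor.
\]
For fixed $d$, we have $L^*\to\infty$. For $d\leq n^\delta$, the quantity
$L^*$ eventually exceeds any prescribed constant, provided that $\delta$ is
small enough.

We have $L\leq\log n$ and
$Nd^{3L}\leq(\beta^{1/2}d^3)^L\leq n^{1-\eta}$. By
Lemma~\ref{lem:random-sparse}, the graph $G_n$ is $(N,L)$-sparse with
probability $1-o(1)$. Moreover, $\beta^{L^*/2}=n^{c_*}$ and
\[
    \log t=\tfrac12(1-\eta)^2L^*\log\beta-O(\log L^*),
\]
where the implied constant depends only on $k$ and $\gamma$. Hence, once
$L^*$ is large in terms of $k$ and $\gamma$,
\begin{equation}
    t\geq n^{(1-3\eta)c_*}+2.
    \label{eq:level}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
The coloring system is $(1/k,1/\beta)$-mixing, and $1/\beta<\rho$. Choose
$\delta$ so small that, for large $n$, both \eqref{eq:level} and
$L\geq L_0(1/k,1/\beta,\rho)$ hold. Whenever $G_n$ is $(N,L)$-sparse,
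Theorem~\ref{thm:extension} gives a level-$t$ family of colorings.
Proposition~\ref{prop:duality}(i) with $W=\varnothing$ then gives
$\Deg_k(G_n)>t-2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:size}]
Fix $R\geq4$ with $2/(R-1)<\eta$, so that $\lambda_R<\rho$. Since $d$ is
fixed, the expected number of cycles of length at most $R$ is bounded, and
the maximum degree is $o(\log n)$ with high probability. We may therefore
assume that $G_n$ is $(N,L)$-sparse, has maximum degree at most $\log n-1$,
and has at most $\log n$ vertices on such cycles. Then at most $(\log n)^2$
vertices are not good. With $\Delta:=(\log n)^R$, balls of radius $R$ and
$2R$ have at most $\Delta$ and $\Delta^2$ vertices, respectively.

Let $W$ be any scattered set, and let $c:W\to[k]$. The graph $G_n-W$ is
$(N,L)$-sparse. By Lemma~\ref{lem:precoloring} and
Theorem~\ref{thm:extension}, it has a level-$t$ family of colorings that
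respect $c$. Coloring $W$ according to $c$ extends this to a level-$t$
family on $G_n$. Call a monomial \emph{wide} if it mentions more than $t-2$
vertices. By Proposition~\ref{prop:duality}(i), no such pair $(W,c)$ kills
all wide monomials of a refutation.

Now choose the pair at random. Activate each good vertex independently with
probability $1/(2\Delta)$. Let $W$ consist of the active vertices that have
no other active vertex within distance $R$, and color them independently and
uniformly. The set $W$ is scattered, and it contains any given good vertex
with probability at least $1/(4\Delta)$.

Among the vertices mentioned by a wide monomial, we can greedily choose at
least $(t-2-(\log n)^2)/\Delta^2$ good ones at pairwise distance greater
than $2R$. For each of them, fix one of its variables in the monomial. That
variable is set to zero with probability at least $1/(4k\Delta)$. These
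events are independent, because they depend on disjoint balls. By
\eqref{eq:level} and $3\eta<\gamma$, the monomial survives with probability
at most
\[
    \exp\Bigl(-\frac{t-2-(\log n)^2}{4k\Delta^3}\Bigr)
    \leq\exp\bigl(-n^{(1-\gamma)c_*}\bigr)
\]
for large $n$. Some wide monomial of the refutation survives for every
outcome. A union bound shows that there are at least
$\exp(n^{(1-\gamma)c_*})$ of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homomorphism}]
Let each $\pi_v$ be uniform on $\Z/(2r+1)\Z$, and put
\[
    \psi_{uv}(a,a'):=\frac{2r+1}2\,\1\{a-a'=\pm1\}.
\]
The admissible labelings are the homomorphisms to $C_{2r+1}$, and every edge
has $\lambda_e=\lambda:=\cos(\pi/(2r+1))\in[1/2,1)$. If $G_n$ has no odd
cycle shorter than $2r+1$, then (M3) holds. The system is then
$(\kappa,\lambda)$-mixing for some $\kappa=\kappa(r)$.

For this proof, fix $\rho\in(\lambda,1)$ and take
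$L:=\lfloor\log n/(4\log d)\rfloor$ and $N:=\lfloor\rho^{-L/2}\rfloor$.
Since $1/\rho<2<d$, we have $Nd^{3L}\leq n^{7/8}$. Also,
$\lfloor N/(6L^2)\rfloor\geq n^c$ for some $c=c(r,d)>0$ and all large $n$.
The result follows from Lemma~\ref{lem:random-sparse} and
Theorem~\ref{thm:extension}.
\end{proof}

\section{Concluding remarks}
\label{sec:discussion}

Sherali--Adams needs polynomial degree and weakly exponential size to refute
colorability of a sparse random graph. For fixed $k$ and large $d$, this
places it strictly between two other systems on the same random regular
graphs. Sum-of-squares has refutations of degree two~\cite{BKM}, polynomial
calculus needs linear degree~\cite{CdRNPR}, and Sherali--Adams needs degree
$n^{\Theta(\log k/\log d)}$.

The lower bounds use only local sparsity of the graph and mixing along
trails. The correction factors are multiplicative, so they preserve every
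hard constraint. They are close to one because a small subgraph contains few
trails, even though the whole graph contains many.

The exact exponent is not determined here. For fixed $k$, the ratio
$c^*/c_*$ tends to six as $d\to\infty$. A factor of three comes from
Lemma~\ref{lem:chains}, since a subdivided cubic graph has three chains per
unit of excess. A factor of two comes from summing over both ends of a
strand when bounding the correction. It would be interesting to know whether
either factor reflects a refutation better than that of
Proposition~\ref{prop:upper}.

\appendix

\subsection{Counting skeletons and trails}
\label{app:counting}

We prove the two estimates stated in Section~\ref{sec:peeling}. The first
follows the enumeration of cyclic skeletons in~\cite{Zhu}: paths of
degree-two vertices are suppressed, and the resulting multigraphs are
counted by excess.

\begin{proof}[Proof of Lemma~\ref{lem:random-sparse}]
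Suppose that a connected subgraph with $m\leq N$ edges and excess $\xi$
violates sparsity. Then $1\leq\xi\leq N$ and $m<3L\xi$. Deleting leaves
preserves these properties, so we may assume that the minimum degree is at
least two. By Lemma~\ref{lem:chains}, the subgraph is a subdivision of a
connected multigraph with at most $2\xi$ vertices and at most $3\xi$ edges.

Such a multigraph consists of a spanning tree and a multiset of $\xi+1$
further edges. There are at most $16^\xi$ unlabeled trees with at most
$2\xi$ vertices. The number of isomorphism types is therefore at most
\[
    16^\xi\binom{4\xi^2+\xi}{\xi+1}
    \leq16^\xi(4e\xi)^{\xi+1}
    \leq(A_1\xi)^\xi
\]
for an absolute constant $A_1$. A subdivision is specified by at most $3\xi$
positive lengths with sum less than $3L\xi$. For each multigraph, this gives
at most $(eL)^{3\xi}$ choices.

Fix one resulting graph. It has $m-\xi$ vertices, so in the binomial model
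its expected number of copies is at most
\[
    n^{m-\xi}(d/n)^m\leq(d^{3L}/n)^\xi.
\]
In the configuration model for $d$-regular graphs, $m$ specified edges are
all present with probability at most
$d^{2m}/(dn-2m)^m\leq(d/(n-N))^m$. Since $NL=o(n)$, this changes the bound
by a factor of at most $(1-N/n)^{-3L\xi}\leq2^\xi$ for large $n$. Using
$\xi\leq N$, we find in both cases that sparsity fails with probability at
most
\[
    \sum_{\xi\geq1}\Bigl(\frac{2e^3A_1NL^3d^{3L}}n\Bigr)^\xi=o(1).
\]
For fixed $d$, the configuration model is simple with probability bounded
away from zero, and it is uniform conditional on being
simple~\cite{Bollobas}. The conclusion therefore holds in the regular model.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:trails}]
Assume that there is at least one such trail. Choose trails from $u$ to $v$
of length between $1$ and $2L$ one at a time, each containing an edge not
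used before, for as long as possible. Let $U_j$ be the union of the first
$j$ trails. It is connected and has at most $2Lj$ edges.

Every trail after the first increases the excess. Indeed, each new vertex is
first entered along its own new edge, whereas the last new edge of the trail
enters an old vertex. Thus $\ex(U_j)\geq j-2$. If $U_7$ existed, sparsity
would give $5\leq14/3$. The process therefore stops with a graph $U$ that
contains all the trails in question, has at most $12L$ edges, and satisfies
$\ex(U)\leq4$.

Every vertex of $U$ other than $u$ and $v$ has degree at least two. By
Lemma~\ref{lem:chains} with $S=\{u,v\}$, there are at most $18$ chains. A
trail from $u$ to $v$ is a sequence of distinct chains with orientations,
and the number of such sequences is bounded by an absolute constant.
\end{proof}

\subsection{Block functions and random marks}
\label{app:blocks}

We next give the two constructions used in Section~\ref{sec:weights}.

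\begin{proof}[Proof of Lemma~\ref{lem:block}]
Fix an edge $uv$ and a mean-zero function $\varphi$ on $\Omega_u$. By (M1),
the function $\widetilde\varphi:=(I-T_{uv}T_{vu})^{-1}\varphi$ is well
defined and satisfies $\|\widetilde\varphi\|_2\leq\|\varphi\|_2/\kappa$. The
operators $T_{uv}$ and $T_{vu}$ take values in the mean-zero functions, so
$\widetilde\varphi$ and $T_{vu}\widetilde\varphi$ have mean zero. Define
\[
    (J_{uv}\varphi)(a,a')
    :=\widetilde\varphi(a)-(T_{vu}\widetilde\varphi)(a').
\]
Using $\psi_{uv}=1+f_{uv}$, we obtain
\begin{equation}
\begin{aligned}
    \sum_a\pi_u(a)\psi_{uv}(a,a')(J_{uv}\varphi)(a,a')&=0,\\
    \sum_{a'}\pi_v(a')\psi_{uv}(a,a')(J_{uv}\varphi)(a,a')
    &=(\widetilde\varphi-T_{uv}T_{vu}\widetilde\varphi)(a)=\varphi(a).
\end{aligned}
\label{eq:lifting}
\end{equation}
Since $\|\cdot\|_\infty\leq\kappa^{-1/2}\|\cdot\|_2$ on each label space, we
also have $\|J_{uv}\varphi\|_\infty\leq2\kappa^{-3/2}\|\varphi\|_\infty$.

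Now let $P=v_0\cdots v_m$ with $m\geq3$. The kernel $f_P$ has mean zero in
each argument. Apply the linear map $J_{v_0v_1}$ to its first argument and
$J_{v_mv_{m-1}}$ to its second. These operations commute and give a function
$h_P(a_0,a_1,a_{m-1},a_m)$. Let $P^\circ:=v_1\cdots v_{m-1}$. By
\eqref{eq:path-kernel} and \eqref{eq:decay}, we have $\psi_{P^\circ}\geq1/2$
when $m$ is large in terms of $\kappa$ and $\lambda$. Set
\[
    q_P(a_0,\ldots,a_m)
    :=\frac{h_P(a_0,a_1,a_{m-1},a_m)}{\psi_{P^\circ}(a_1,a_{m-1})}.
\]
This definition is symmetric under reversal. The denominator does not
involve $a_0$, so the first identity in \eqref{eq:lifting} gives
\eqref{eq:block-end}. In \eqref{eq:block-transfer}, the sum over
$a_2,\ldots,a_{m-2}$ cancels the denominator. The second identity in
\eqref{eq:lifting}, applied at each end, then leaves $f_P(a_0,a_m)$.
Finally, $\|q_P\|_\infty\leq8\kappa^{-5}\lambda^m$, which is at most
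$\rho_1^m$ for all sufficiently large $m$.
\end{proof}

For the marks, we use two published results. Holroyd and
Liggett~\cite[Theorem~1]{HL} constructed a random proper four-coloring of
$\Z$ that is invariant under translations and reflections and is
$1$-dependent. This means that its restrictions to any two sets at distance
greater than one are independent. Holroyd, Hutchcroft, and
Levy~\cite[Theorem~1]{HHL} constructed, for every $p\geq3$, a random proper
four-coloring of the $p$-cycle that is invariant under rotations and
reflections. Its restriction to any $p-1$ consecutive vertices has the law
of the coloring of $\Z$ on $p-1$ consecutive integers.

\begin{proof}[Proof of Lemma~\ref{lem:marks}]
We prove the lemma for $b=2^i$ and $B=B_i:=6^i$ by induction on $i$, which
suffices. For $i=0$, take the set of all positions and $s_0:=1$.

Suppose that the sets at stage $i$ have been constructed with parameter
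$s_i$, and put $s_{i+1}:=s_i+3B_i$. Let $M_i$ be the stage-$i$ set on $\Z$,
or on $\Z/m\Z$ with $m\geq s_{i+1}$. In the second case it has at least
three points. Color the points of $M_i$, in their linear or cyclic order,
with an independent copy of the appropriate four-coloring. Let $M_{i+1}$
consist of the points whose color in $\{1,2,3,4\}$ exceeds the colors of
both neighboring points. The required invariances are inherited from those
of $M_i$ and the coloring.

Two neighboring points cannot both be local maxima. A monotone run of colors
has at most three steps, so a local maximum occurs at least once in every
six steps. The gaps of $M_{i+1}$ therefore lie between $2^{i+1}$ and
$6^{i+1}$, which proves (i).

For (ii), extend each interval $I$ by $B_i$ positions on both sides to an
interval $I^+$. The set $M_{i+1}\cap I$ is a fixed function of $M_i\cap I^+$
and the colors of its points. Each extended interval is followed by at least
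$s_i+B_i$ positions lying in none of them. By induction, the sets
$M_i\cap I^+$ are independent and have the same laws as on $\Z$. Moreover,
each separating stretch contains a point of $M_i$. Condition on $M_i$ and,
in the cyclic case, omit one such point. The remaining colors then have the
law of the coloring of $\Z$. By $1$-dependence, the color sequences in the
different intervals $I^+$ are conditionally independent, and the law of each
depends only on its length. This proves (ii) at stage $i+1$.
\end{proof}

\subsection{The upper bound}
\label{app:upper}

The proof averages over independent random walks from a common root, as
in~\cite{OS}. Kothari and Lin~\cite{KL} give a general form of the sampling
inequality used below.

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Friedman's theorem~\cite{Friedman} states that, for fixed $d\geq3$ and
$\varepsilon>0$, with probability $1-o(1)$ all adjacency eigenvalues of a
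random $d$-regular graph other than the largest have absolute value at most
$2\sqrt{d-1}+\varepsilon$. We may thus assume that the nontrivial
eigenvalues of the random-walk matrix $\mathsf P$ have absolute value at
most a fixed $\sigma<2/\sqrt d$. Then $\beta\sigma<1$. Let $j\geq2$ be the
least integer with $\sqrt n\,(\beta\sigma)^{2j}\leq1/2$, and put
\[
    r:=40j^2\beta^{2j}+2,\qquad t:=r(j+2).
\]
Then $t=n^{c'+o(1)}$, where $c':=\log\beta/\log((\beta\sigma)^{-2})<c^*$. By
Proposition~\ref{prop:duality}(ii), it suffices to show that there is no
level-$t$ family of colorings.

Suppose that there is one. Represent the colors by $k$ unit vectors with
pairwise inner products $-1/\beta$, and let $\zeta(v)$ be the vector
assigned to $v$. Let
$\mathsf C_{uv}:=\E\langle\zeta(u),\zeta(v)\rangle$ under $D_{\{u,v\}}$, and
let $\nu$ be the average entry of the matrix $\mathsf C$. Define
\[
    a_i:=\frac1n\tr(\mathsf P^i\mathsf C)-\nu.
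\]
Then $a_0=1-\nu$ and $a_1=-1/\beta-\nu$. If $\Pi$ is the orthogonal
projection onto the constant vectors, the Cauchy--Schwarz inequality gives
\[
    |a_{2j}|
    \leq\frac1n\|\mathsf P^{2j}-\Pi\|_F\,\|\mathsf C\|_F
    \leq\sqrt n\,\sigma^{2j}.
\]
Define a linear functional on real polynomials by
$\mathcal L(z^i):=\beta^ia_i$.

Choose a uniform root. For $h=1,\ldots,r$, independently choose a random
walk $X^h_0,\ldots,X^h_j$ from the root and a uniform vertex $U^h$. At most
$t$ vertices are involved, and we color them according to their local
distribution. For a polynomial $p(z)=\sum_{i\leq j}p_iz^i$ with
$\sum_i|p_i|\leq2$, put
\[
    Y_h:=\sum_{i\leq j}p_i\beta^i\bigl(\zeta(X_i^h)-\zeta(U^h)\bigr).
\]
We have $\|Y_h\|\leq4\beta^j$. By consistency of the family and symmetry of
$\mathsf P$, we also have $\E\langle Y_h,Y_{h'}\rangle=\mathcal L(p^2)$ for
$h\neq h'$. Expanding $\E\|\sum_hY_h\|^2\geq0$ and
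$\E\|\sum_h\zeta(U^h)\|^2\geq0$ gives
\begin{equation}
    \mathcal L(p^2)\geq-\frac{16\beta^{2j}}{r-1},
    \qquad
    \nu\geq-\frac1{r-1}.
    \label{eq:local-positivity}
\end{equation}

Now apply $\mathcal L$ to the identity
\[
    z^{2j}+2jz+2j-1
    =j(z+1)^2+\sum_{i=0}^{j-2}(j-1-i)(z^{i+2}-z^i)^2.
\]
The coefficients of the squares sum to at most $j^2$. By
\eqref{eq:local-positivity}, the right side is sent to at least
$-16j^2\beta^{2j}/(r-1)$. The left side is sent to
\[
    \beta^{2j}a_{2j}-1-(2j\beta+2j-1)\nu
    \leq-\frac12+\frac{4j\beta}{r-1}.
\]
Hence $r-1\leq40j^2\beta^{2j}$, contrary to the choice of $r$.
\end{proof}

\end{document}
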